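# The Feigin–Loktev conjecture on fusion products is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feigin and Loktev conjectured in 1998 that the fusion product of modules over a current algebra is independent of the evaluation parameters and is associative. We disprove both statements for irreducible $\mathfrak{sl}_N$-modules with their highest weight vectors. We also disprove the weaker statement that the graded character is independent of the parameters. As a consequence, the arc algebra of a flag variety in a general multiprojective embedding need not be quadratic, in contrast with the semi-infinite Plücker algebra.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra. Let $\mathcal U=U(\mathfrak g[t])=\bigoplus_k\mathcal U_k$ be graded by degree in $t$. For a $\mathfrak g[t]$-module $M$, write $M^c$ for its twist by $t\mapsto t+c$. Let $\mathrm{Conf}_n\subset\mathbb C^n$ be the set of tuples with distinct coordinates.

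Let $M_1,\dots,M_n$ be finite-dimensional graded cyclic $\mathfrak g[t]$-modules, and let $z\in\mathrm{Conf}_n$. Then $M_1^{z_1}\otimes\dots\otimes M_n^{z_n}$ is generated by the tensor product of the cyclic vectors [FL, §1.1]. Let $I\subset\mathcal U$ be the annihilator of that vector. The *fusion product* is the associated graded module
$$(M_1*\dots*M_n)(z)=\mathcal U/\operatorname{gr}I,$$
where $\operatorname{gr}I$ is spanned by the top-degree components of elements of $I$. It is unchanged by affine substitutions $z_i\mapsto az_i+c$, so for two factors the parameters can be omitted.

The basic case is that of irreducible $\mathfrak g$-modules $V(\lambda_i)$, placed in degree zero and generated by their highest weight vectors. In this case we write $I_z$ for $I$, and $F_\lambda(z)$ for the fusion product.

**Conjecture** (Feigin–Loktev [FL, Conjecture 1.8]).

1. The isomorphism class of $(M_1*\dots*M_n)(z)$ does not depend on $z$.
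2. The fusion product is associative. In particular, $(M_1*M_2)*M_3\cong M_1*(M_2*M_3)\cong M_1*M_2*M_3$.

They also predicted the weaker statement that the graded character does not depend on $z$ [FL, §1.2]. This would give generalized Kostka polynomials for arbitrary highest weights, with no genericity condition on $z$.

### Previous results

Independence of the parameters is known for the following families.

- Irreducible $\mathfrak{sl}_2$-modules [FL].
- Fundamental $\mathfrak{sl}_N$-modules (Chari–Loktev [CL]).
- Demazure modules $D(\ell,\ell\lambda)$ of a fixed level (Fourier–Littelmann [FoL]).
- Kirillov–Reshetikhin modules. The result for characters is due to Ardonne–Kedem [AK] and Di Francesco–Kedem [DK], and the result for modules to Naoi [N].
- Families of Demazure modules of different levels in simply-laced types, where associativity also holds (Dumanski [D]).

See [KL] for fusion powers of a single module. Khoroshkin and Makedonskyi record both parts of the conjecture as open in October and November 2026 [KM1, KM2].

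The conjecture is closely tied to arc spaces of flag varieties. Feigin and Makedonskyi [FM] used fusion products to show that the algebra of dual global Weyl modules in type $A$ is defined by the quadratic semi-infinite Plücker relations. Makedonskyi [M] reproved this, extended it to type $C$, and proposed applying his method more generally. Further positive results appear in [DF, DFF, DFMM]. In [DF], freeness of the dual of a graded component of an arc algebra, called a *global module*, is linked to the behaviour of fusion products.

### New results

**Theorem A.** Let $d$ be a sufficiently large integer and let $\mathfrak g=\mathfrak{sl}_{24d}$. Put
$$\begin{aligned}
\mu_1&=\omega_{d}+\omega_{3d}+\omega_{5d}+\omega_{7d},\\
\mu_2&=\omega_{9d}+\omega_{11d}+\omega_{13d}+\omega_{15d},\\
\mu_3&=\omega_{17d}+\omega_{19d}+\omega_{21d}+\omega_{23d},
\end{aligned}$$
and let $V_1=V(\mu_3+\mu_1)$, $V_2=V(\mu_1+\mu_2)$, $V_3=V(\mu_2+\mu_3)$. Then the $\mathfrak g[t]$-modules
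$$(V_1*V_2*V_3)(0,s,1)\quad(s\in\mathbb C\setminus\{0,1\}),$$
$$(V_1*V_2)*V_3,\qquad V_1*(V_2*V_3),\qquad (V_1*V_3)*V_2$$
are pairwise non-isomorphic.

Thus both parts of the conjecture fail for three factors, the smallest possible number.

**Theorem B.** Let $n\ge5$, and let $z^0$ be any $n$-tuple of distinct rational numbers. There exist $N$ and dominant weights $\lambda_1,\dots,\lambda_n$ of $\mathfrak{sl}_N$ such that the Hilbert series of $F_\lambda(z^0)$ differs from that of $F_\lambda(z)$ for generic $z$.

For irreducible $SL_N$-modules $V_i$ with highest weight vectors $v_i$, define the *arc algebra* $\mathcal A(V_1,V_2,\dots)\subset\mathbb C[SL_N[[t]]]$. It is generated by the coefficients of the series $\langle\phi,g(t)v_i\rangle$, for $\phi\in V_i^*$. For the fundamental modules this is the quadratic algebra of [FM, M].

**Theorem C.** For the modules of Theorem A, the ideal of relations of $\mathcal A(V_1,V_2,V_3)$ is not generated by quadrics. The global module
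$$R=\mathcal U\cdot(v_1\otimes v_2\otimes v_3)\subset V_1[z_1]\otimes V_2[z_2]\otimes V_3[z_3]$$
is not free over its highest weight algebra $\mathbb C[z_1,z_2,z_3]$.

**Corollary D.** Theorems A and B hold, with suitable weights, for every classical simple Lie algebra of sufficiently large rank. Moreover, for each $n\geq3$ and sufficiently large rank, there are $\lambda_1,\dots,\lambda_n$ such that $F_\lambda(z)\cong F_\lambda(z')$ only when $z$ and $z'$ differ by an affine substitution.

We do not estimate the rank required. The method leaves open the cases of small rank and exceptional type, and the character statement for three or four factors.

### Method

Skew Howe duality converts relations in a tensor product of evaluation modules into polynomial equations for a set $O_z$ of block triangular diagonalizable matrices. Passing to the fusion product corresponds to taking the limit of $O_{\varepsilon z}$ as $\varepsilon\to0$.

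We arrange that a general matrix in $O_z$ determines a subspace solving a certain Schubert problem. At a particular nilpotent matrix $X_0$, this problem has two solutions. Two branches of $O_{\varepsilon z}$ therefore collide at $X_0$. The limit remembers the direction of their collision, and this direction depends on $z$.

Limits of triangular matrices were used in [BDK] to study fusion of Mirković–Vilonen cycles. The idea of exchanging two summands of the same dimension was suggested by the examples in [KS, L, BKK]. No results of these four papers are used. Beyond textbook material, we need only two theorems.

- **Central polynomials** (Formanek [Fo]). For each $m$ there is a noncommutative polynomial without constant term whose values on $m\times m$ complex matrices are all scalar and are not all zero.
- **Skew Howe duality** [H]. For a finite-dimensional space $E$, the image of $U(\mathfrak{gl}_N)$ in $\operatorname{End}\bigwedge^k(\mathbb C^N\otimes E)$ is the full commutant of $GL(E)$. The centre of $\mathfrak{gl}_N$ acts by scalars, so the same holds for $U(\mathfrak{sl}_N)$.

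## 2. A problem about matrices

### 2.1. Two patterns

A *pattern* consists of integers $n$ and $b$, vectors $\kappa_1,\dots,\kappa_n,\sigma_1,\dots,\sigma_n\in\mathbb Z_{\ge0}^n$ with coordinate sum $b$, and three *marked* indices $k_1<k_2<k_3$. We use only the following two patterns. Here $e_i$ denotes a standard basis vector.

**Pattern I.** Take $n=3$ and $b=1$. All indices are marked, and
$$(\kappa_k)=(e_1,e_2,e_3),\qquad(\sigma_k)=(e_2,e_3,e_1).$$

**Pattern II.** Take $n=5$ and integers $0<p,q<b$. Put
$$\alpha=pe_2+(b-p)e_3,\qquad\bar\alpha=(b-p)e_2+pe_3,$$
$$\beta=qe_4+(b-q)e_5,\qquad\bar\beta=(b-q)e_4+qe_5.$$
The marked indices are $1,3,5$, and
$$(\kappa_k)=(be_1,\bar\alpha,\alpha,\bar\beta,\beta),\qquad(\sigma_k)=(\alpha,\bar\alpha,\beta,\bar\beta,be_1).$$

Write $\kappa_{\le k}=\kappa_1+\dots+\kappa_k$, and similarly for $\sigma$. Both patterns have the following properties.

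- **(P1)** If $k$ is marked, $\kappa_k$ and $\sigma_k$ have disjoint supports. Otherwise $\kappa_k=\sigma_k$.
- **(P2)** $\kappa_{\le n}=\sigma_{\le n}=(b,\dots,b)$ and $\kappa_1=\sigma_n=be_1$.
- **(P3)** If $i\ne1$ and $(\kappa_{\le k})_i>0$, then $(\sigma_{\le k})_i=b$.

Define a linear map $\delta:\mathbb C^n\to\mathbb C^3$ by
$$\delta_j(z)=(\kappa_{k_j}-\sigma_{k_j})\cdot z,$$
where the dot denotes the standard bilinear form. Explicitly,
$$\delta(z)=\begin{cases}(z_1-z_2,\ z_2-z_3,\ z_3-z_1)&\text{in Pattern I},\\ (bz_1-\alpha\cdot z,\ \ \alpha\cdot z-\beta\cdot z,\ \ \beta\cdot z-bz_1)&\text{in Pattern II}.\end{cases}$$

We shall construct weights for which $F_\lambda(z)$ determines the subspace $\mathbb C\delta(z)\subset\mathbb C^3$. Fix either pattern for the rest of Sections 2 and 3.

### 2.2. Triples of flags

A *triple* in a vector space $W$ of dimension $4c$ consists of three flags
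$$0=P_j^0\subset P_j^1\subset\dots\subset P_j^4=W,\qquad\dim P_j^r=rc,\qquad j=1,2,3.$$
Call it *transversal* if $W=P_1^{r_1}\oplus P_2^{r_2}\oplus P_3^{r_3}$ whenever $r_1+r_2+r_3=4$. Its *projectors* are then the projections onto the summands of all these decompositions.

A subspace $U\subset W$ is *balanced* if $\dim(U\cap P_j^r)=\frac r4\dim U$ for all $j$ and $r$.

**Lemma 1.**

(a) For a transversal triple, a subspace is balanced if and only if it is stable under all projectors.

(b) In dimension $4b$ there are two non-isomorphic transversal triples that have no nonzero proper balanced subspace.

*Proof.* (a) Put $f_j(r)=\dim(U\cap P_j^r)$. Stability means that
$$f_1(r_1)+f_2(r_2)+f_3(r_3)=\dim U\quad\text{whenever }r_1+r_2+r_3=4.$$
A balanced subspace satisfies these equations. Conversely, comparing the equations for $(r+1,0,3-r)$ and $(r,1,3-r)$ gives $f_1(r+1)-f_1(r)=f_2(1)$ for $0\le r\le3$. Hence $f_1$ is linear. The same holds for $f_2$ and $f_3$.

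(b) The variety of triples is irreducible of dimension $18b^2$. The transversal triples form a dense open subset.

Fix a subspace $U$ of dimension $4c$, with $0<c<b$, and put $e=b-c$. A flag satisfying $\dim(U\cap P^r)=rc$ induces flags in $U$ and $W/U$. The flags inducing a given pair form one orbit of $\operatorname{Hom}(W/U,U)$. The stabilizer consists of the flag-preserving maps, so this orbit has dimension $16ce-10ce$. The flags in question therefore form a variety of dimension
$$6c^2+6e^2+6ce=6b^2-6ce.$$
The subspace $U$ varies in a Grassmannian of dimension $16ce$. So the triples admitting a balanced subspace of dimension $4c$ lie in a subvariety of dimension at most $18b^2-2ce$.

Thus a dense open set of triples has the required properties. It is not a single orbit, because $\dim GL_{4b}=16b^2<18b^2$. ∎

Choose two such triples, in spaces $W_+$ and $W_-$. From now on,
$$W=W_+\oplus W_-,\qquad\dim W=8b,\qquad H=\mathrm{id}_{W_+}\oplus(-\mathrm{id}_{W_-}).$$
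Let $P$ be the direct sum of the two triples. It is transversal and is preserved by $H$.

**Lemma 2.** There is a noncommutative polynomial $C$ in the projectors with the following properties.

(a) Its value on the triple $P$ is $C(P)=\mathrm{id}_{W_+}\oplus0$.

(b) Let $P'$ be any transversal triple in $W$ with a balanced subspace $U$ of dimension $4b$. Then $C(P')$ preserves $U$ and acts by a scalar on each of $U$ and $W/U$.

*Proof.* Let $\mathcal F$ be the free algebra with one generator for each projector. By Lemma 1, $W_+$ and $W_-$ are simple $\mathcal F$-modules. They are non-isomorphic, since the members of the flags are images of projectors. By the density theorem, $\mathcal F\to\operatorname{End}W_+\times\operatorname{End}W_-$ is surjective.

Take a central polynomial $f$ for matrices of size $4b$. Rescale it so that $f(Y_1,\dots,Y_r)=\mathrm{id}$ for some $Y_i\in\operatorname{End}W_+$. Choose $y_i\in\mathcal F$ mapping to $(Y_i,0)$, and put $C=f(y_1,\dots,y_r)$. Then (a) holds. In (b), both $U$ and $W/U$ are $\mathcal F$-modules of dimension $4b$, so $C$ acts on each by a scalar. ∎

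### 2.3. The sets $O_z$

Let $E=W^{(1)}\oplus\dots\oplus W^{(n)}$ be a sum of $n$ copies of $W$. Put
$$E^{>k}=W^{(k+1)}\oplus\dots\oplus W^{(n)}.$$
For each marked index $k=k_j$, insert the subspaces $P_j^r\oplus E^{>k}$, $r=1,2,3$, between $E^{>k}$ and $E^{>k-1}$. Here $P_j^r$ is placed in $W^{(k)}$. This gives a flag
$$E=\mathcal E^0\supset\mathcal E^1\supset\dots\supset\mathcal E^L=0,\qquad L=n+9.$$
Let $\mathfrak p\subset\mathfrak{gl}(E)$ be its stabilizer.

To a step $\mathcal E^{l-1}/\mathcal E^l$ lying in the $k$-th block, attach the vector
$$\gamma_l=\begin{cases}\kappa_k+\sigma_k&\text{if $k$ is marked},\\4(\kappa_k+\sigma_k)&\text{otherwise}.\end{cases}$$
Given $z\in\mathrm{Conf}_n$, say that an operator has *type* $\gamma\in\mathbb Z^n_{\ge 0}$ if its characteristic polynomial is $\prod_i(x-z_i)^{\gamma\cdot e_i}$. Define
$$O_z=\{X\in\mathfrak p:\ X\text{ is diagonalizable and has type }\gamma_l\text{ on }\mathcal E^{l-1}/\mathcal E^l\text{ for all }l\}.$$
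This set is stable under conjugation by the parabolic subgroup with Lie algebra $\mathfrak p$.

Let $X_0\in\mathfrak p$ be the shift
$$X_0(w_1,\dots,w_n)=(0,w_1,\dots,w_{n-1}).$$
For $a\in\mathbb C^3$, let $\xi(a)\in\mathfrak p$ be block diagonal, with $a_jH$ in block $k_j$ and zero in the unmarked blocks. For a polynomial map $\Phi$ on $\mathfrak p$, write
$$\partial_a\Phi=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\Phi\big(X_0+s\,\xi(a)\big).$$

The first proposition produces the collision direction $\xi(\delta(z))$.

**Proposition 3.** There are finitely many linear maps $D_\nu:\mathbb C^n\to\mathfrak p$ and constants $c_\nu$ such that
$$\sum_\nu c_\nu=0,\qquad\sum_\nu c_\nu D_\nu(z)=\xi(\delta(z)),$$
and $D_\nu(z)+xX_0\in O_z$ for all $z\in\mathrm{Conf}_n$ and $x\in\mathbb C$.

*Proof.* Let $W'$ be one of $W_\pm$, and let $\rho$ be one of the sequences $\kappa,\sigma$. We define operators $A_1,\dots,A_n$ on $W'$, linear in $z$.

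For a marked index $k=k_j$, fix a basis of $W'$ adapted to its $j$-th flag. This basis consists of four groups of $b$ vectors. Label the vectors so that the label $i$ occurs $(\rho_k)_i$ times in each group. Let $A_k$ multiply a vector labelled $i$ by $z_i$. Then $A_k$ preserves the flag and has type $\rho_k$ on each step.

In Pattern II, define the two remaining operators by
$$A_2=z_2+z_3-A_3,\qquad A_4=z_4+z_5-A_5\qquad\text{if }\rho=\kappa,$$
$$A_2=z_2+z_3-A_1,\qquad A_4=z_4+z_5-A_3\qquad\text{if }\rho=\sigma.$$
They have types $4\rho_2$ and $4\rho_4$.

We claim that $\operatorname{diag}(A_1,\dots,A_n)+xX_0$ is diagonalizable on $(W')^{\oplus n}$ for $z\in\mathrm{Conf}_n$. Group together each pair of adjacent blocks related by the formulas above. The operator is then block triangular, and its diagonal blocks have disjoint spectra. Each diagonal block is either scalar or of the form
$$Y=\begin{pmatrix}A&0\\x&z_i+z_{i+1}-A\end{pmatrix},\qquad(A-z_i)(A-z_{i+1})=0.$$
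Direct multiplication gives $(Y-z_i)(Y-z_{i+1})=0$. This proves the claim.

Now use $\kappa$ on $W_+$ and $\sigma$ on $W_-$. As the labellings vary, the direct sums form a finite family of block diagonal operators $D(z)$ with $D(z)+xX_0\in O_z$. Exchanging $\kappa$ and $\sigma$ gives a second such family.

The average of $A_k$ over all labellings is the scalar $(\rho_k\cdot z)/b$. So the averages of the two families differ in block $k$ by
$$b^{-1}\big((\kappa_k-\sigma_k)\cdot z\big)H.$$
By (P1), their difference is $b^{-1}\xi(\delta(z))$. Multiplying by $b$ gives the required combination. ∎

The second proposition gives equations that exclude every other direction $\xi(a)$.

**Proposition 4.** For every sufficiently large $d$ there is a homogeneous polynomial map $\tau:\mathfrak p\to\mathbb C^3$ of degree $d$ such that

(a) $\tau(O_z)\subset\mathbb C\delta(z)$ for every $z\in\mathrm{Conf}_n$;

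(b) $\partial_a\tau=a$ for every $a\in\mathbb C^3$.

*Proof.* **Step 1: a rational map.** Let $X\in\mathfrak p$, and let $\iota_1:W\to E$ be the inclusion of the first summand. Suppose that $\iota_k:W\to E^{>k-1}$ has been defined and induces an isomorphism
$$\bar\iota_k:W\to E^{>k-1}/E^{>k}.$$
Put
$$A_k=\bar\iota_k^{\,-1}X\bar\iota_k\in\operatorname{End}W,\qquad\iota_{k+1}=X\iota_k-\iota_kA_k.$$
Then $\iota_{k+1}$ takes values in $E^{>k}$. For $k=k_j$, pull back the flag induced by $\mathcal E^\bullet$ along $\bar\iota_k$. This gives a flag $P_j(X)$ in $W$, stable under $A_k$.

Let $\Omega\subset\mathfrak p$ be the Zariski open set on which $\bar\iota_1,\dots,\bar\iota_n$ are successively invertible and the triple $P(X)$ is transversal. Replacing $X$ by $cX$, with $c\neq0$, replaces $\iota_k$ by $c^{k-1}\iota_k$ and $A_k$ by $cA_k$. It leaves $P(X)$ unchanged. In particular, $\Omega$ is stable under scaling.

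Let $C^\circ(X)$ be the traceless part of $C(P(X))$, and set
$$\tau_j^\circ(X)=\operatorname{tr}\big(A_{k_j}C^\circ(X)\big),\qquad j=1,2,3.$$
The map $\tau^\circ$ is regular on $\Omega$ and homogeneous of degree one.

For $X=X_0+\xi(a)$, each $\iota_k$ is the inclusion of $W^{(k)}$. Thus $X\in\Omega$, $P(X)=P$, $A_{k_j}=a_jH$ and $C^\circ(X)=H/2$. Consequently
$$\tau^\circ(X_0+\xi(a))=4b\,a.\tag{1}$$

**Step 2: a common invariant subspace.** Let $X\in O_z\cap\Omega$. Each $A_k$ is diagonalizable of type $4(\kappa_k+\sigma_k)$. By (P2), the subspace
$$U=\operatorname{im}(A_1-z_1)\subset W$$
has dimension $4b$. We claim that
$$A_kU\subset U\quad\text{and}\quad A_k|_U\text{ has type }4\sigma_k\qquad(1\le k\le n).\tag{2}$$

Let $S\subset E$ be the smallest $X$-stable subspace containing $\iota_1U$, and let $S_k$ be its image in $E/E^{>k}$. Write $m_{ki}$ for the multiplicity of $z_i$ on $S_k$.

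Since $X$ is diagonalizable, the $z_i$-eigenspace of $S$ is the image of $\iota_1U$ under a spectral projector. Hence $m_{ki}\le4b$. Also $m_{ki}\le4(\kappa_{\le k}+\sigma_{\le k})_i$, which is the multiplicity of $z_i$ on $E/E^{>k}$. We deduce that
$$m_{ki}\le4(\sigma_{\le k})_i\qquad\text{for all }k,i.\tag{3}$$
For $i\ne1$ this follows from (P3). For $i=1$ and $k=n$ it follows from (P2). For $i=1$ and $k<n$, the eigenvalue $z_1$ occurs neither on $S_1=\bar\iota_1U$ nor on $E^{>1}/E^{>k}$, so $m_{k1}=0$.

Summing (3) over $i$ gives $\dim S_k\le4bk$.

We now prove (2), together with $\iota_kU\subset S$, by induction on $k$. Suppose that $\iota_1U,\dots,\iota_kU\subset S$. Their images in $E/E^{>k}$ are independent and have total dimension $4bk$. They therefore span $S_k$, and equality holds in (3) for this $k$.

It follows that the kernel of $S_k\to S_{k-1}$ is exactly $\bar\iota_kU$, where $S_0=0$. This kernel is $X$-stable and has type $4\sigma_{\le k}-4\sigma_{\le k-1}=4\sigma_k$. This proves (2) for $k$. Finally,
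$$\iota_{k+1}U=(X\iota_k-\iota_kA_k)U\subset S,$$
which completes the induction.

**Step 3: the value of $\tau^\circ$ on $O_z$.** Keep $X$ and $U$ as in Step 2, and let $k=k_j$ be marked. By (2) and (P1), $U$ is the sum of the eigenspaces of $A_k$ indexed by the support of $\sigma_k$. The subspace $P_j^r(X)$ is $A_k$-stable of type $r(\kappa_k+\sigma_k)$. Hence
$$\dim\big(U\cap P_j^r(X)\big)=rb.$$
So $U$ is balanced for $P(X)$.

By Lemma 2, the traceless operator $C^\circ(X)$ acts on $W/U$ by some scalar $h$ and on $U$ by $-h$. By (2), $A_k$ has type $4\kappa_k$ on $W/U$ and type $4\sigma_k$ on $U$. Therefore
$$\tau^\circ(X)=4h\,\delta(z).\tag{4}$$

**Step 4: clearing denominators.** The complement of $\Omega$ is a closed cone not containing $X_0$. Choose a homogeneous polynomial $\varphi$ vanishing on it, with $\varphi(X_0)=1$. For large $e$, the map $\varphi^e\tau^\circ/(4b)$ extends to a homogeneous polynomial map on $\mathfrak p$ that vanishes outside $\Omega$.

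It satisfies (a) by (4). It satisfies (b) by (1), since $\tau^\circ(X_0)=0$. Multiplying by powers of a linear form with value $1$ at $X_0$ gives all larger degrees. ∎

## 3. From matrices to fusion products

### 3.1. A family of representations

Fix $d$ and $\tau$ as in Proposition 4. Put $N=2dL$ and $\mathfrak g=\mathfrak{sl}_N$, and define
$$\lambda_i=\sum_{l=1}^L(\gamma_l)_i\,\omega_{(2l-1)d},\qquad i=1,\dots,n.\tag{5}$$
In Pattern I these are the weights of Theorem A.

Form a chain $E_1\supseteq\dots\supseteq E_N$ by listing $\mathcal E^0=E$ exactly $d$ times, each of $\mathcal E^1,\dots,\mathcal E^{L-1}$ exactly $2d$ times, and $\mathcal E^L=0$ exactly $d$ times. Let $f_1,\dots,f_N$ be the standard basis of $\mathbb C^N$. Put
$$Q=\bigoplus_r f_r\otimes E_r,\qquad\Lambda=\textstyle\bigwedge^{\dim Q}(\mathbb C^N\otimes E),$$
and let $v\in\Lambda$ span the top exterior power of $Q$.

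For $X\in\mathfrak p$, the map $y\otimes t^k\mapsto y\otimes X^k$ is a Lie algebra homomorphism $\mathfrak g[t]\to\mathfrak{gl}(\mathbb C^N\otimes E)$. It defines a representation $\varrho_X$ of $\mathcal U$ on $\Lambda$. For $u\in\mathcal U$, put
$$\Phi_u(X)=\varrho_X(u)v.$$
This is a polynomial map $\mathfrak p\to\Lambda$. It is homogeneous of degree $k$ when $u\in\mathcal U_k$.

**Lemma 5.** Let $z\in\mathrm{Conf}_n$ and $X\in O_z$. Then $u\in I_z$ if and only if $\Phi_u(X)=0$.

*Proof.* Let $E(i)$ be the $z_i$-eigenspace of $X$. Then
$$\textstyle\bigwedge(\mathbb C^N\otimes E)=\bigotimes_i\bigwedge(\mathbb C^N\otimes E(i)),$$
and $\mathfrak g[t]$ acts on the $i$-th factor by evaluation at $z_i$.

Each $E_r$ is $X$-stable. So $v=v_1\otimes\dots\otimes v_n$, where $v_i$ spans the top exterior power of $\bigoplus_rf_r\otimes(E_r\cap E(i))$. This subspace is stable under the upper triangular matrices in $\mathfrak{gl}_N$. Thus $v_i$ is a highest weight vector. Its weight is the partition $(\dim(E_r\cap E(i)))_r$, which corresponds to $\lambda_i$.

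Hence $v$ is the product of the highest weight vectors in a submodule isomorphic to $\bigotimes_iV(\lambda_i)^{z_i}$. ∎

### 3.2. Lifting the equations to $\mathcal U$

Let $v'$ span the line
$$\bigotimes_{r\le N-d}\det E_r\ \subset\ \bigotimes_{r\le N-d}\textstyle\bigwedge E.$$
This line is $\mathfrak p$-stable, so it generates an irreducible $GL(E)$-module $B$. Put
$$T_0=\operatorname{End}(E)^{\otimes d},\qquad T=T_0^{\oplus3}.$$
For a $\mathfrak p$-submodule $K\subset T$, let $\widetilde K\subset T\otimes B$ be the $\mathfrak{gl}(E)$-submodule generated by $K\otimes v'$.

**Lemma 6.** We have $\widetilde K\cap(T\otimes v')=K\otimes v'$.

*Proof.* Choose a Borel subalgebra of $\mathfrak{gl}(E)$ inside $\mathfrak p$, and let $\mathfrak l$ be a standard Levi subalgebra of $\mathfrak p$. The weight $\chi$ of $v'$ takes the value $0$ on the simple coroots of $\mathfrak l$, and $2d$ on the other simple coroots. Every weight of $T$ takes a value at least $-2d$ on each coroot.

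Let $\eta_1,\dots,\eta_m$ be the highest weights of the irreducible $\mathfrak l$-constituents of $T$, with multiplicity. By the preceding bounds, all the weights $\chi+\eta_j$ are dominant for $\mathfrak{gl}(E)$.

Let $\rho$ be the half-sum of the positive roots of $\mathfrak{gl}(E)$. By Weyl's character formula for $\mathfrak l$, the expressions
$$e^{\chi+\rho}\operatorname{ch}T\qquad\text{and}\qquad\sum_je^{\chi+\eta_j+\rho}$$
have the same antisymmetrization over the Weyl group of $\mathfrak l$. They therefore have the same antisymmetrization over the full Weyl group. So $T\otimes B$ is the direct sum of the $m$ irreducible modules with highest weights $\chi+\eta_j$.

Now take any composition series $0=K_0\subset\dots\subset K_m=T$ of $\mathfrak p$-modules. Its factors are irreducible $\mathfrak l$-modules on which the nilradical of $\mathfrak p$ acts trivially. Hence $\widetilde K_j/\widetilde K_{j-1}$ is zero or is generated by one highest weight vector, and so has length at most one. Since $v'$ generates $B$, we have $\widetilde K_m=T\otimes B$, which has length $m$. Thus every inclusion $\widetilde K_{j-1}\subset\widetilde K_j$ is strict.

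It follows that $K\subsetneq K'$ always implies $\widetilde K\subsetneq\widetilde{K'}$. The $\mathfrak p$-submodule $K'=\{y\in T:y\otimes v'\in\widetilde K\}$ contains $K$ and satisfies $\widetilde{K'}=\widetilde K$. Therefore $K'=K$. ∎

**Proposition 7.** There are elements $u_{ij}\in\mathcal U_d$ and linear functionals $\ell_i\in\Lambda^*$, for $1\le i,j\le3$, with the following properties.

(a) If $z\in\mathrm{Conf}_n$, $\psi\in\mathbb C^3$ and $\psi\cdot\delta(z)=0$, then $\sum_j\psi_ju_{ij}\in I_z$ for every $i$.

(b) $\sum_i\ell_i\circ\Phi_{u_{ij}}=\tau_j$ for every $j$. In particular,
$$\sum_i\ell_i(\partial_a\Phi_{u_{ij}})=a_j\qquad(a\in\mathbb C^3).\tag{6}$$

*Proof.* Let $\mathsf e_{r,s}$ denote the matrix units of $\mathfrak{gl}_N$, and put
$$u_*=\prod_{r=1}^d(\mathsf e_{N+1-r,\,r}\otimes t)\in\mathcal U_d.$$
Write $\bigwedge(\mathbb C^N\otimes E)=\bigotimes_r\bigwedge(f_r\otimes E)$. For $r\le d$, the factors of $v$ in positions $r$ and $N+1-r$ are a volume form on $E$ and $1$. The $r$-th factor of $u_*$ removes a vector from the volume form, applies $X$ to it, and places the result in position $N+1-r$. Under the identification
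$$\textstyle\bigwedge^{\dim E-1}E\otimes E\cong\operatorname{End}(E)\otimes\det E,$$
the outcome is $X$ times the volume form, up to a sign independent of $X$.

Distinct factors of $u_*$ affect disjoint positions. So there is a $GL(E)$-equivariant embedding $T_0\otimes B\subset\Lambda$ under which
$$\Phi_{u_*}(X)=X^{\otimes d}\otimes v'.$$
We use it to regard $T\otimes B$ as a submodule of $\Lambda^{\oplus3}$.

Let $K\subset T$ be spanned by all vectors
$$(\psi_1X^{\otimes d},\ \psi_2X^{\otimes d},\ \psi_3X^{\otimes d}),\qquad z\in\mathrm{Conf}_n,\quad X\in O_z,\quad\psi\cdot\delta(z)=0.$$
It is a $\mathfrak p$-submodule, since each $O_z$ is stable under the parabolic subgroup.

Choose functionals $\hat\tau_j\in T_0^*$ with $\hat\tau_j(X^{\otimes d})=\tau_j(X)$ for $X\in\mathfrak p$. By Proposition 4(a), the functional $\hat\tau=(\hat\tau_1,\hat\tau_2,\hat\tau_3)$ on $T$ vanishes on $K$. By Lemma 6, there is a functional $\ell=(\ell_1,\ell_2,\ell_3)$ on $\Lambda^{\oplus3}$ such that
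$$\ell|_{\widetilde K}=0,\qquad\ell(y\otimes v')=\hat\tau(y)\quad(y\in T).$$

Let $\pi=(\pi_{ij})$ be a $GL(E)$-equivariant projection of $\Lambda^{\oplus3}$ with kernel $\widetilde K$. Then $\ell\pi=\ell$. By skew Howe duality, each $\pi_{ij}\in\operatorname{End}_{GL(E)}\Lambda$ is the action of an element $p_{ij}\in U(\mathfrak g)=\mathcal U_0$. Set $u_{ij}=p_{ij}u_*$, so that
$$\Phi_{u_{ij}}(X)=\pi_{ij}(X^{\otimes d}\otimes v').$$

The set $O_z$ is nonempty by Proposition 3. So (a) follows from $\pi(K\otimes v')=0$ and Lemma 5. The identity $\ell\pi=\ell$ gives (b), and Proposition 4(b) then gives (6). ∎

### 3.3. An invariant of the fusion product

For a left ideal $J\subset\mathcal U$, define a subspace of $\mathbb C^3$ by
$$\mathcal L(J)=\{a\in\mathbb C^3:\ \partial_a\Phi_u=0\text{ for all }u\in J\}.$$
This definition does not involve $z$.

The next statement allows coordinates of $z$ to coincide, so that it also applies to iterated fusion products.

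**Theorem 8.** Let $z\in\mathbb C^n$, and let $I\subset\mathcal U$ be a left ideal such that

(i) $\Phi_u(D_\nu(z)+xX_0)=0$ for all $u\in I$, all $\nu$ and all $x\in\mathbb C$;

(ii) $\sum_j\psi_ju_{ij}\in I$ for all $i$ whenever $\psi\cdot\delta(z)=0$.

Then $\mathcal L(\operatorname{gr}I)=\mathbb C\delta(z)$. In particular,
$$\mathcal L(\operatorname{gr}I_z)=\mathbb C\delta(z)\qquad\text{for all }z\in\mathrm{Conf}_n.\tag{7}$$

*Proof.* Let $u=u_k+u_{k-1}+\dots+u_0\in I$, with $u_m\in\mathcal U_m$. We first show that $\partial_{\delta(z)}\Phi_{u_k}=0$. This is clear if $k=0$. If $k\ge1$, the coefficient of $x^{k-1}$ in (i) gives
$$(\mathrm d\Phi_{u_k})_{X_0}\big(D_\nu(z)\big)+\Phi_{u_{k-1}}(X_0)=0.$$
Multiply by $c_\nu$ and sum over $\nu$. By Proposition 3, the second term cancels and the first becomes $\partial_{\delta(z)}\Phi_{u_k}$. Thus $\delta(z)\in\mathcal L(\operatorname{gr}I)$.

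Conversely, let $a\in\mathcal L(\operatorname{gr}I)$, and let $\psi\cdot\delta(z)=0$. The elements in (ii) are homogeneous, so they lie in $\operatorname{gr}I$. By (6),
$$\psi\cdot a=\sum_i\ell_i\Big(\partial_a\Phi_{\sum_j\psi_ju_{ij}}\Big)=0.$$
This holds for every such $\psi$, so $a\in\mathbb C\delta(z)$.

For $z\in\mathrm{Conf}_n$, the ideal $I_z$ satisfies (i) by Proposition 3 and Lemma 5. It satisfies (ii) by Proposition 7. This gives (7). ∎

## 4. Proofs of the main results

We need one elementary fact about families of kernels.

**Lemma 9.** Let $\mathrm{ev}_s:Y\to Z$, $s\in\mathbb C$, be linear maps with $\dim Z<\infty$, such that each $\mathrm{ev}_s(y)$ is polynomial in $s$. Suppose that the rank is maximal at $s=0$. Then for every $u\in\ker\mathrm{ev}_0$ there is a continuous family $u(s)\in\ker\mathrm{ev}_s$ with $u(0)=u$. It is defined for small $s$ and lies in a finite-dimensional subspace of $Y$.

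*Proof.* Choose $y_1,\dots,y_r$ whose images form a basis of $\operatorname{im}\mathrm{ev}_0$. By maximality of the rank, their images form a basis of $\operatorname{im}\mathrm{ev}_s$ for small $s$. Write $\mathrm{ev}_s(u)=\sum_ig_i(s)\,\mathrm{ev}_s(y_i)$. By Cramer's rule the $g_i$ are continuous, and $g_i(0)=0$. Take $u(s)=u-\sum_ig_i(s)y_i$. ∎

### Proof of Theorem A

Use Pattern I. In each module of the theorem, the weight space of weight $\lambda_1+\lambda_2+\lambda_3$ is one-dimensional and is spanned by the cyclic vector. Its annihilator $J$, and hence $\mathcal L(J)$, is therefore an invariant of the isomorphism class. This holds even for isomorphisms that do not respect the grading.

By (7), the invariant of $(V_1*V_2*V_3)(0,s,1)$ is the line
$$\mathbb C\,(-s,\ s-1,\ 1).$$
These lines are distinct for distinct $s$.

We next compute the invariant of $(V_1*V_2)*V_3$. Choose a splitting $\bigoplus_kG_k$ of the fusion filtration on $V_1^0\otimes V_2^1$, and denote the action on this module by $\varrho$. For $s\ne0$, let $\theta_s$ act on $G_k$ by $s^k$. Let $y\otimes t^m$ act by
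$$s^m\,\theta_s^{-1}\varrho(y\otimes t^m)\,\theta_s.$$
The operator $\varrho(y\otimes t^m)$ raises the filtration by at most $m$, so this expression is polynomial in $s$. We obtain a family of modules $M_s$, $s\in\mathbb C$, on a fixed space with a fixed cyclic vector. It satisfies $M_s\cong V_1^0\otimes V_2^s$ for $s\ne0$, and $M_0=V_1*V_2$.

Let $\mathrm{ev}_s:\mathcal U\to M_s\otimes V_3^1$ be the action on the product of the cyclic vectors. Put $z(s)=(0,s,1)$. For $s\ne0,1$, the kernel of $\mathrm{ev}_s$ is $I_{z(s)}$. The map $\mathrm{ev}_0$ is surjective, and its kernel $I$ satisfies
$$\mathcal U/\operatorname{gr}I=(V_1*V_2)*V_3.$$
We check the hypotheses of Theorem 8 for $I$ and $z(0)$.

For (i), let $u\in I$ and take $u(s)$ from Lemma 9. Then $\Phi_{u(s)}(D_\nu(z(s))+xX_0)=0$ for small $s\ne0$. Let $s\to0$.

For (ii), let $\psi\cdot\delta(z(0))=0$. Since $\delta(z(0))\ne0$, there is a continuous family $\psi(s)$ with $\psi(0)=\psi$ and $\psi(s)\cdot\delta(z(s))=0$. Then $\mathrm{ev}_s\big(\sum_j\psi_j(s)u_{ij}\big)=0$ for small $s\ne0$. Again let $s\to0$.

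So the invariant of $(V_1*V_2)*V_3$ is $\mathbb C\delta(0,0,1)=\mathbb C(0,-1,1)$. The same argument gives
$$\mathbb C\delta(1,0,0)=\mathbb C(1,0,-1)\quad\text{for }V_1*(V_2*V_3),$$
$$\mathbb C\delta(0,1,0)=\mathbb C(-1,1,0)\quad\text{for }(V_1*V_3)*V_2.$$
These three lines correspond to the omitted values $s=0,1,\infty$. Hence all the invariants are distinct. ∎

### Proof of Theorem B

By taking all but five of the modules to be trivial, we may assume that $n=5$. Renumber the factors so that
$$z_2^0,\ z_4^0<z_1^0<z_3^0,\ z_5^0.$$
Since these numbers are rational, there are integers $0<p,q<b$ such that
$$pz_2^0+(b-p)z_3^0=qz_4^0+(b-q)z_5^0=bz_1^0.$$
Use Pattern II with these integers, and the weights (5). Then $\delta(z^0)=0$. By Proposition 7(a), every $u_{ij}$ belongs to $I_{z^0}$.

Put $a=\delta(e_1)=(b,0,-b)$. By (6), one of the elements $u=u_{ij}$ satisfies
$$\partial_a\Phi_u\ne0.\tag{8}$$

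Let $\mathrm{ev}_z:\mathcal U_{\le d}\to\bigotimes_iV(\lambda_i)^{z_i}$ be the action on the product of the highest weight vectors. It depends polynomially on $z$, so its rank is maximal on a dense Zariski open set. For $z\in\mathrm{Conf}_5$, this rank is the dimension of the part of $F_\lambda(z)$ of degree at most $d$.

Suppose that the rank is maximal at $z^0$. Apply Lemma 9 along the line $z(s)=z^0+se_1$. It gives elements $u(s)\in I_{z(s)}\cap\mathcal U_{\le d}$ tending to $u$. Their degree-$d$ components $u(s)_d$ lie in $\operatorname{gr}I_{z(s)}$ and also tend to $u$.

Since $\delta(z(s))=sa$, formula (7) gives $\partial_a\Phi_{u(s)_d}=0$ for small $s\ne0$. Letting $s\to0$ contradicts (8). Therefore
$$\dim F_\lambda(z^0)_{\le d}<\dim F_\lambda(z)_{\le d}$$
for generic $z$. ∎

### Proof of Theorem C

Use Pattern I, and now regard $z_1,z_2,z_3$ as variables. Put
$$\mathbf V=V_1[z_1]\otimes V_2[z_2]\otimes V_3[z_3],\qquad\mathbf v=v_1\otimes v_2\otimes v_3,$$
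where $y\otimes t^k$ acts on the $i$-th factor as $z_i^ky$. Thus $R=\mathcal U\mathbf v$.

The weights $\lambda_i$ are linearly independent. Choose Cartan elements $h_i$ dual to them. The identity $z_i\,u\mathbf v=u\,(h_i\otimes t)\mathbf v$ shows that $R$ is a $\mathbb C[z_1,z_2,z_3]$-submodule of $\mathbf V$. It also identifies this ring with the highest weight algebra, which is the image of $U(\mathfrak h[t])$ acting on $\mathbf v$. In the same way,
$$R_{12}=\big(\mathcal U\cdot(v_1\otimes v_2)\big)\otimes V_3[z_3]$$
is a $\mathbb C[z_1,z_2,z_3]$-submodule. Define $R_{13}$ and $R_{23}$ similarly, and put
$$R'=R_{12}\cap R_{13}\cap R_{23}\supset R.$$

*The inclusion $R\subset R'$ is strict.* Proposition 7(a) gives
$$\delta_k(z)\,u_{ij}\mathbf v=\delta_j(z)\,u_{ik}\mathbf v$$
on $\mathrm{Conf}_3$, and hence identically. The linear forms $\delta_j$ are pairwise coprime. So there are $w_i\in\mathbf V$, homogeneous of degree $d-1$, with
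$$u_{ij}\mathbf v=\delta_j(z)\,w_i.\tag{9}$$

The quotient $\mathbf V/R_{12}$ is a module of polynomials in $z_3$, so multiplication by $z_2-z_3$ is injective on it. By (9), $w_i\in R_{12}$. The same argument applies to the other two pairs. Thus $w_i\in R'$.

Suppose that all the $w_i$ lie in $R$, say $w_i=y_i\mathbf v$ with $y_i\in\mathcal U_{d-1}$. For any point $z\in\mathrm{Conf}_3$, we then have $u_{ij}-\delta_j(z)y_i\in I_z$. So all the $u_{ij}$ lie in $\operatorname{gr}I_z$. By (6), this forces $\mathcal L(\operatorname{gr}I_z)=0$, contradicting (7). Hence some $w=w_i$ lies in $R'\setminus R$.

*The module $R$ is not free.* Both $\delta_1w$ and $\delta_2w$ belong to $R$, and $\delta_2(\delta_1w)=\delta_1(\delta_2w)$. If $R$ were free, coprimality would give $\delta_1w\in\delta_1R$. This would imply $w\in R$.

*The arc algebra is not quadratic.* Its space of generators is the graded dual of $\bigoplus_iV_i[z_i]$. The ideal of relations is $\mathbb Z^3$-graded, by the right action of the maximal torus and the linear independence of the $\lambda_i$.

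A polynomial of multidegree $(1,1,1)$ in the generators is an element $f$ of the graded dual of $\mathbf V$. It is a relation exactly when $f(g\mathbf v)=0$ for all $g\in SL_N[[t]]$. This function factors through a connected algebraic group $SL_N(\mathbb C[t]/t^k)$. So it vanishes exactly when $f\in R^\perp$.

The same reasoning describes the bilinear relations. It also shows that there are no linear relations, since $\mathcal Uv_i=V_i[z_i]$. In multidegree $(1,1,1)$, the ideal generated by the quadratic relations is therefore
$$R_{12}^\perp+R_{13}^\perp+R_{23}^\perp=(R')^\perp.$$
This is strictly smaller than $R^\perp$. ∎

### Proof of Corollary D

Let $\mathfrak s\cong\mathfrak{sl}_N$ be the subalgebra of $\mathfrak g$ given by a Dynkin subdiagram of type $A_{N-1}$. Let $M$ be a $\mathfrak g[t]$-module generated by a vector of weight $\lambda$ that is killed by $\mathfrak n_+[t]$ and is an eigenvector for $\mathfrak h[t]$. Write $M^{\mathfrak s}$ for the sum of the weight spaces whose weights differ from $\lambda$ by an element of the root lattice of $\mathfrak s$.

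By the PBW theorem, the degree filtration on $M$ is obtained by applying $U(\mathfrak n_-[t])$ to the cyclic vector. Only monomials in $(\mathfrak n_-\cap\mathfrak s)[t]$ contribute to $M^{\mathfrak s}$. The operation $M\mapsto M^{\mathfrak s}$ also commutes with tensor products of such modules. Hence it takes their fusion products, including iterated ones, to fusion products over $\mathfrak s$. It takes $V(\lambda)$ to the irreducible $\mathfrak s$-module with the restricted highest weight.

Every classical Dynkin diagram of sufficiently large rank contains the required subdiagram. Extending the highest weights therefore transfers Theorem A.

It also transfers Theorem B. In each weight space, the dimension in degrees at most $d$ is at most its generic value. So a strict drop in $F_\lambda(z^0)^{\mathfrak s}$ gives a strict drop in $F_\lambda(z^0)$.

For the last assertion, choose $n-2$ disjoint subdiagrams of type $A_{24d-1}$, indexed by $i=3,\dots,n$. On the $i$-th subdiagram, let $\lambda_1,\lambda_2,\lambda_i$ restrict to the three weights of Theorem A, and let the other weights restrict to zero. By Theorem A, the isomorphism class of $F_\lambda(z)$ determines every ratio
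$$\frac{z_2-z_1}{z_i-z_1},\qquad i=3,\dots,n.$$
These ratios determine $z$ up to an affine substitution. ∎

## References

[AK] E. Ardonne, R. Kedem, *Fusion products of Kirillov–Reshetikhin modules and fermionic multiplicity formulas*, arXiv:math/0602177.

[BDK] R. Bai, A. Dranowski, J. Kamnitzer, *Computing fusion products of MV cycles using the Mirković–Vybornov isomorphism*, arXiv:2106.07101.

[BKK] P. Baumann, J. Kamnitzer, A. Knutson, *The Mirković–Vilonen basis and Duistermaat–Heckman measures*, arXiv:1905.08460.

[CL] V. Chari, S. Loktev, *Weyl, Demazure and fusion modules for the current algebra of $\mathfrak{sl}_{r+1}$*, Adv. Math. 207 (2006), 928–960.

[DK] P. Di Francesco, R. Kedem, *Proof of the combinatorial Kirillov–Reshetikhin conjecture*, arXiv:0710.4415.

[D] I. Dumanski, *A geometric approach to Feigin–Loktev fusion product and cluster relations in coherent Satake category*, arXiv:2308.05268.

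[DF] I. Dumanski, E. Feigin, *Reduced arc schemes for Veronese embeddings and global Demazure modules*, arXiv:1912.07988.

[DFF] I. Dumanski, E. Feigin, M. Finkelberg, *Beilinson–Drinfeld Schubert varieties and global Demazure modules*, arXiv:2003.12930.

[DFMM] I. Dumanski, E. Feigin, I. Makedonskyi, I. Makhlin, *On reduced arc spaces of toric varieties*, arXiv:2208.10432.

[FL] B. Feigin, S. Loktev, *On generalized Kostka polynomials and quantum Verlinde rule*, arXiv:math/9812093.

[FM] E. Feigin, I. Makedonskyi, *Semi-infinite Plücker relations and Weyl modules*, arXiv:1709.05674.

[Fo] E. Formanek, *Central polynomials for matrix rings*, J. Algebra 23 (1972), 129–132.

[FoL] G. Fourier, P. Littelmann, *Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions*, Adv. Math. 211 (2007), 566–593.

[H] R. Howe, *Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond*, Israel Math. Conf. Proc. 8 (1995), 1–182.

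[KS] M. Kashiwara, Y. Saito, *Geometric construction of crystal bases*, Duke Math. J. 89 (1997), 9–36.

[KM1] A. Khoroshkin, I. Makedonskyi, *On fusion product and N!/k-conjecture*, arXiv:2610.07461.

[KM2] A. Khoroshkin, I. Makedonskyi, *Generalized parabolic Demazure modules and the N!/2-conjecture for two-row diagrams*, arXiv:2611.02749.

[KL] D. Kus, P. Littelmann, *Fusion products and toroidal algebras*, Pacific J. Math. 278 (2015), 427–445.

[L] B. Leclerc, *Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$*, Transform. Groups 8 (2003), 95–104.

[M] I. Makedonskyi, *Semi-infinite Plücker relations and arcs over toric degeneration*, arXiv:2006.04172.

[N] K. Naoi, *Tensor products of Kirillov–Reshetikhin modules and fusion products*, Int. Math. Res. Not. 2017, 5667–5709.
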